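# Frame flows on negatively curved four-manifolds and the Hopf invariants of invariant fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a smooth closed oriented four-manifold of negative sectional curvature. If its frame flow is not ergodic, then a finite cover carries a unit normal field which is parallel along geodesics. We prove, without any pinching assumption, that such a field comes from a Kähler structure whenever it is fiberwise homotopic to a complex structure. Any other invariant field has Fourier degree $k\ge 7$ and Hopf index between $1$ and $(k-5)/2$. The proof uses resultants to factor a power of a Killing spinor, and then applies a Bochner argument to the factors. As an application, we obtain Brin's holonomy conjecture for pointwise $1/61$-pinched four-manifolds.

## 1. Introduction

Let $M$ be a smooth closed connected oriented Riemannian manifold of negative sectional curvature. The frame flow on the oriented orthonormal frame bundle $\mathrm F(M)$ moves a frame by parallel transport along the geodesic determined by its first vector. It preserves the Liouville–Haar measure, and it preserves the holonomy bundle. For Zariski dense convex cocompact locally symmetric spaces of rank one, Chow–Sarkar [CS22] proved exponential mixing on the holonomy bundle with respect to the Bowen–Margulis–Sullivan measure. One would like to know whether holonomy is also the only obstruction in variable curvature.

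Wu [Wu26] recently proved that the frame flow on $\mathrm F(M)$ is exponentially mixing if and only if it is ergodic. What remains is Brin's *holonomy conjecture* [Bri82, Conjecture 2.9], which predicts ergodicity whenever the holonomy group is the full special orthogonal group. Brin–Gromov [BG80] proved ergodicity in odd dimensions other than $7$. In dimension four, Cekić–Lefeuvre–Moroianu–Semmelmann [CLMS24] proved it for pinching greater than $0.2928\ldots$. Zhang–Zhang [ZZ26] proved it for strictly $1/4$-pinched metrics in every dimension. At pinching $1/4$ Kähler metrics appear, so an argument which goes further must distinguish them from other possible obstructions.

From now on, $\dim M=4$. An *invariant field* is a smooth odd map $f$ which assigns to each $w\in \mathrm T^1(M)$ a unit vector orthogonal to $w$ and which is parallel along geodesics. If the frame flow is not ergodic, then a finite cover of $M$ carries an invariant field [CLMS24, Theorem 3.8]. By [GPSU16, Theorem 4.1], an invariant field is given on all fibers by homogeneous polynomials of some fixed odd degree. We call the least such number $k$ its *degree*. A Kähler structure $J$ gives the invariant field $f(w)=Jw$, with $k=1$.

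Identify a tangent space with the quaternions. Then
$$
f_1(w)=f(w)w^{-1},\qquad f_2(w)=w^{-1}f(w)
$$
are maps $S^3\to S^2$. Define the *Hopf index* $\iota(f)$ to be the smaller of the absolute values of their Hopf invariants. It does not depend on the point or on the identification. It vanishes exactly when $f$ is homotopic to an orthogonal complex structure through unit tangent fields on $S^3$.

**Theorem 1.1.** *Let $f$ be an invariant field of degree $k$ on $M$. Then either $f(w)=Jw$ for a parallel orthogonal complex structure $J$, or*
$$
1\le \iota(f)\le \frac{k-5}{2}.
$$
*In particular, the metric is Kähler if $f$ is homotopic on one fiber to a complex structure, or if $k\le5$.*

Theorem 1.1 assumes neither pinching nor analyticity. We say that $M$ is *pointwise $\delta$-pinched* if the sectional curvatures at every $x\in M$ lie in $[-\kappa(x),-\delta\kappa(x)]$ for some $\kappa(x)>0$.

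**Theorem 1.2.** *Suppose that $M$ is pointwise $\delta$-pinched with $\delta>31-8\sqrt{15}=0.0161\ldots$, for instance with $\delta=1/61$. Then either a finite cover of $M$ is Kähler, or the frame flow on $\mathrm F(M)$ is ergodic and exponentially mixing.*

In the first case, the unitary frame flow of the cover is ergodic by [BG80].

These results fall short of the full holonomy conjecture in dimension four. When $\delta\le31-8\sqrt{15}$, we do not exclude invariant fields with $1\le\iota(f)\le(k-5)/2$.

### 1.1. Outline of the proof of Theorem 1.1

We first lift $f_1$ to a polynomial spinor $\Psi$ of degree $e=(k-1)/2$. Polynomial spinor lifts are also used in dimensions $7$ and $8$ in [ZZ26]. Restricting $\Psi$ to complex null vectors produces a nonzero Killing spinor $U$ of type $(2e+2,2e)$.

Killing spinors of *balanced* type $(p,p)$ with $p>0$ are trace-free conformal Killing tensors, and these vanish in negative curvature [DS10]. The type of $U$ is not balanced, which is why the usual Pestov and Weitzenböck estimates require pinching.

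We use the nonlinear condition $|f|=1$. On each line tangent to the null quadric, it becomes a Bézout identity between the components of $\Psi$. Taking resultants gives a smooth factorization
$$
U^{2e}=\Phi_0\Phi_1.
$$
The imbalances of the two factors are $4(e-n)$ and $4n$, where $n$ is the topological degree of $\Psi:S^3\to S^3$. Unless $0<n<e$, some monomial in the factors is balanced.

It then suffices to prove that a balanced function cannot *divide* a nonzero Killing spinor. A smooth factor need not satisfy the Killing equation, but we show that it does so up to a square integrable potential. This potential disappears when the Bochner identity is concentrated on the zero set of the factor, as in the Poincaré–Lelong formula.

### 1.2. Organization of the paper

Section 2 contains the background. We construct the spinor lift in §3 and the factorization in §4. Section 5 rules out balanced factors. Theorems 1.1 and 1.2 are proved in §6.

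## 2. Preliminaries

### 2.1. Spinors and frames

We realize the quaternions as the matrices
$$
w=\begin{pmatrix}\lambda&\zeta\\-\bar\zeta&\bar\lambda\end{pmatrix},\qquad (\lambda,\zeta)\in\mathbb C^2.
$$
Their complexification is the space of complex $2\times2$ matrices, on which the squared norm extends to the irreducible polynomial $q=\det$. The group $\mathrm{Spin}(4)=\mathrm{SU}(2)\times\mathrm{SU}(2)$ acts by $w\mapsto h_1wh_2^{-1}$.

Over a ball in $M$, we thus have spinor bundles $S_1,S_2$ with $T_{\mathbb C}M=S_1\otimes S_2^*$. The null vectors are the products $\pi_1\otimes\pi_2$. The bundles $\Lambda_j=\mathfrak{su}(S_j)$ are defined on all of $M$, and are the two eigenbundles of the Hodge star $*$ on $\Lambda^2TM$. Reversing the orientation interchanges the two indices.

Choose the standard frame $(e_1,\dots,e_4)$ so that
$$
v:=e_1+ie_2=2v_0,\qquad v_0=\begin{pmatrix}1&0\\0&0\end{pmatrix}.
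$$
Let $h_{\alpha,\beta}=(\operatorname{diag}(e^{i\alpha},e^{-i\alpha}),\operatorname{diag}(e^{i\beta},e^{-i\beta}))$. A function $\Phi$ on $\mathrm F(M)$, or on a local spin frame bundle, has *type* $(p_1,p_2)$ if
$$
\Phi(zh_{\alpha,\beta})=e^{i(p_1\alpha-p_2\beta)}\Phi(z).
$$

Let $B_1,\dots,B_4$ be the standard horizontal vector fields on $\mathrm F(M)$, and put $Z=B_1+iB_2$. For $a\in\{3,4\}$, let $P_a$ be the complex vertical field which acts on the frame by
$$
P_av=e_a,\qquad P_a\bar v=0,\qquad P_ae_b=-\tfrac12\delta_{ab}\bar v\quad(b=3,4).
$$
All of these fields are divergence free, and
$$
[\bar P_a,\bar Z]=B_a,\qquad [B_a,\bar P_a]=\tfrac12Z. \tag{1}
$$
The field $[\bar Z,B_a]$ is vertical and acts on the frame by $-R(\bar v,e_a)$. Here $R$ is the curvature tensor, with the convention that $\langle R(x,y)y,x\rangle$ is the sectional curvature of an orthonormal pair.

Put $P_\pm=(P_3\pm iP_4)/\sqrt2$. Each bracket $[P_\pm,\bar P_\pm]$ lies in the complexified Lie algebra of the torus $\{h_{\alpha,\beta}\}$ and sends $v$ to $v/2$. Consequently,
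$$
[P_\pm,\bar P_\pm]\Phi=\tfrac p2\Phi\qquad\text{if $\Phi$ has type $(p,p)$}. \tag{2}
$$

We write $X$ for covariant differentiation along the geodesic flow. On a section which is polynomial in $w$, it is given by $X\Psi(w)=(\nabla_w\Psi)(w)$. We have $X=X_++X_-$, where $X_\pm$ changes the degree of a fiberwise spherical harmonic by $\pm1$.

### 2.2. Killing spinors

Let $p_1+p_2$ be even, and let $E$ be a vector bundle with a connection. An $E$-valued *Killing spinor of type $(p_1,p_2)$* is a smooth field $W$ of $E$-valued polynomials of bidegree $(p_1,p_2)$ in $(\pi_1,\pi_2)$ such that
$$
(\nabla_{\pi_1\otimes\pi_2}W)(\pi_1,\pi_2)=0. \tag{3}
$$
Unless $E$ is mentioned, Killing spinors are complex valued. They are closed under multiplication.

We regard a Killing spinor $U$ as a function on $\mathrm F(M)$ by evaluating it at the first basis vectors of $S_1$ and $S_2^*$ in a spin frame. This function has type $(p_1,p_2)$ and satisfies
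$$
ZU=\bar P_3U=\bar P_4U=0. \tag{4}
$$
The first equation is (3). The other two hold because $\bar P_a$ annihilates the two spinors at which we evaluate.

**Lemma 2.1.** *Let $W\not\equiv0$ be an $E$-valued Killing spinor. Then $W$ vanishes to finite order at every point of $M$, and $\{x\in M:W_x=0\}$ is contained in a countable union of smooth surfaces. If $W$ is complex valued, then $|W|^{-s}\in L^1(\mathrm F(M))$ for some $s>0$.*

*Proof.* At a nonzero complex covector $\eta$, the symbol of (3) is multiplication by the nonzero polynomial $\eta(\pi_1\otimes\pi_2)$. It is therefore injective, so the equation has finite type [Spe69]. This means that all derivatives of $W$ of some fixed order are linear combinations, with smooth coefficients, of derivatives of lower order. By uniqueness for ordinary differential equations, $W$ cannot vanish to infinite order at any point.

Suppose that $W$ vanishes to order exactly $m\ge1$ at $x$. Its leading Taylor polynomial solves the constant coefficient version of (3). It cannot have the form $y^mW_1$ for a real linear form $y$, since this would force $dy(\pi_1\otimes\pi_2)W_1=0$. Hence two real components of derivatives of order $m-1$ have independent differentials at $x$. Near $x$, their common zero set is a surface containing every point of vanishing order $m$. This proves the second assertion.

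In the complex valued case, the function $W$ also vanishes to finite order at each point of $\mathrm F(M)$, because its derivatives in $x$ are real analytic on the connected fibers. Compactness and van der Corput's sublevel set estimate give $\operatorname{vol}\{|W|<\epsilon\}\le C\epsilon^{s_0}$ for some $s_0>0$. Any $s\in(0,s_0)$ will do. ∎

The operator $X_+$ on spherical harmonics of degree $j$ is the operator in (3) for type $(j,j)$. In particular, it has injective symbol.

### 2.3. The curvature operator

Let $\mathcal R$ be the curvature operator, so that $\langle\mathcal R(x\wedge y),z\wedge w\rangle=\langle R(x,y)w,z\rangle$. We use Thorpe's trick [Tho71]: a symmetric operator on $\Lambda^2\mathbb R^4$ which is nonnegative on decomposable bivectors becomes positive semidefinite after adding a multiple of $*$. It has two consequences.

First, by compactness and a partition of unity, there are $c>0$ and a continuous function $\tau:M\to\mathbb R$ such that
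$$
\mathcal R+\tau*\le-c\operatorname{Id}. \tag{5}
$$
Second, let $\mathcal G$ be a positive semidefinite form on $\Lambda^2T_xM$ with equal traces on $\Lambda_1$ and $\Lambda_2$. If $M$ is pointwise $\delta$-pinched, then
$$
-\kappa(x)\operatorname{tr}\mathcal G\le\operatorname{tr}(\mathcal R\mathcal G)\le-\delta\kappa(x)\operatorname{tr}\mathcal G. \tag{6}
$$

## 3. Polynomial spinor lifts

Fix an invariant field $f$. The map $f_j$ is an even $\Lambda_j$-valued function on $\mathrm T^1(M)$ with $f_j^2=-1$ and $Xf_j=0$. Let $G_j$ be its homogeneous polynomial extension of least degree, and call that degree $2d_j$.

The restriction of $G_j$ to null vectors is a $\Lambda_j\otimes\mathbb C$-valued Killing spinor, and it is nonzero by minimality of $d_j$. By Lemma 2.1, the closed set
$$
\Sigma=\{x\in M: q\text{ divides }(G_1)_x\text{ or }(G_2)_x\}
$$
has zero three-dimensional Hausdorff measure.

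Reversing the orientation if necessary, we assume that $e:=d_1\le d_2$.

**Proposition 3.1.** *Over every small ball $O\subset M$ there is a smooth field $\Psi$ of $S_1$-valued homogeneous polynomials of degree $e$ such that*
$$
|\Psi|^2=q^e\ \text{ on real vectors},\qquad f_1\Psi=i\Psi,\qquad X\Psi(w)=iA(w)\Psi(w),
$$
*where $A$ is a smooth real one-form. It is unique up to multiplication by a smooth function $O\to S^1$.*

*Proof.* We first work over $O\setminus\Sigma$. On nonzero real vectors, the matrix $q^e-iG_1$ is Hermitian, nonnegative and of rank one, with trace $2q^e$. A common factor of its entries would divide the trace, so there is none. By unique factorization,
$$
q^e-iG_1=2\Psi\Xi,
$$
where the column $\Psi$ and the row $\Xi$ are homogeneous and each has coprime entries. Taking adjoints shows that $\Xi$ is a constant multiple of $\Psi^*$. The constant is positive, and we rescale it to $1$. Thus $\Psi$ has degree $e$, satisfies the first two equations, and is unique up to a phase.

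The map $\Psi\mapsto\Psi\Psi^*$ is proper. If $\dot\Psi\Psi^*+\Psi\dot\Psi^*=0$, then $\dot\Psi$ is pointwise proportional to $\Psi$. By coprimality it is a constant multiple of $\Psi$, and the constant is imaginary. Modulo phase, the map is therefore an embedding near any $\Psi$ with coprime entries. Hence $\Psi$ can locally be chosen smoothly on $O\setminus\Sigma$.

Since $Xf_1=0$, the polynomial $X\Psi$ is pointwise proportional to $\Psi$. By coprimality the ratio is linear in $w$, and it is imaginary because $|\Psi|^2=q^e$. This gives the third equation.

It remains to extend $\Psi$ across $\Sigma$. The $i$-eigenline bundle of $f_1$ is trivial over $\mathrm T^1(O)\cong O\times S^3$, so it has a smooth unit section $\Psi_0$. By solving a Poisson equation on each sphere, we arrange that the fiberwise one-form $\operatorname{Im}\langle d\Psi_0,\Psi_0\rangle$ is coclosed. Write $X\Psi_0=i\psi\Psi_0$, with $\psi$ smooth.

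Over $O\setminus\Sigma$, write $\Psi=e^{i\phi}\Psi_0$. We fix the phase of $\Psi$ by requiring $\phi$ to have mean zero on each sphere. Then $\phi$ is smooth there, and
$$
\Delta_{S^3}\phi=\operatorname{Im}\langle\Delta_{S^3}\Psi,\Psi\rangle.
$$
The right side is a uniformly bounded polynomial of degree at most $2e$. Thus $\phi=\phi_1+\dots+\phi_{2e}$ is a finite sum of bounded fields of spherical harmonics. The equation $X\phi+\psi=A$ gives
$$
X_+\phi_j=-\psi_{j+1}-X_-\phi_{j+2}\qquad(1\le j\le2e), \tag{7}
$$
where $\phi_j=0$ for $j>2e$.

Since $\Sigma$ has zero three-dimensional Hausdorff measure, there are cutoff functions which vanish near $\Sigma$, tend to $1$ off $\Sigma$, and have differentials tending to zero in $L^1$. As the $\phi_j$ are bounded, (7) holds on all of $O$ in the sense of distributions. Elliptic regularity and downward induction on $j$ show that every $\phi_j$ extends smoothly to $O$.

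Hence $e^{i\phi}\Psi_0$ is smooth on $\mathrm T^1(O)$. Its polynomiality, the three equations and uniqueness all follow from the density of $O\setminus\Sigma$. ∎

For $\Psi=(\Psi^1,\Psi^2)^{\mathsf T}$, define $\widehat\Psi=(-\overline{\Psi^2},\overline{\Psi^1})^{\mathsf T}$ on real vectors. This operation does not depend on the spin frame. We extend both polynomials holomorphically to complex vectors. Then
$$
\det(\Psi,\widehat\Psi)=q^e,\qquad X\widehat\Psi=-iA\widehat\Psi. \tag{8}
$$
Define
$$
u=\det\bigl(\pi_1,\Psi(\pi_1\otimes\pi_2)\bigr),\qquad
\hat u=\det\bigl(\pi_1,\widehat\Psi(\pi_1\otimes\pi_2)\bigr),\qquad U=u\hat u.
$$
As functions of the spin frame, $u=\Psi^2(v_0)$ and $\hat u=\widehat\Psi^2(v_0)$.

**Lemma 3.2.** *The field $U$ is a globally defined nonzero Killing spinor of type $(2e+2,2e)$. Moreover, $k=2e+1$.*

*Proof.* A change of phase multiplies $u$ and $\hat u$ by inverse factors, so $U$ is globally defined. In its derivative along $\pi_1\otimes\pi_2$, the terms containing $A$ cancel. Thus $U$ satisfies (3).

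Let $\Psi'(w)=\operatorname{adj}(w)\Psi(w)$. On unit vectors, this is a unit $i$-eigenvector of $f_2$. We have $u_x=0$ exactly when $\Psi'_x$ vanishes on the null cone, that is, when $q$ divides $\Psi'_x$. In that case $(f_2)_x$ has degree at most $2e-2$. This is impossible for $x\notin\Sigma$, since $d_2\ge e$.

Thus $u_x\ne0$ for $x\notin\Sigma$. The same holds for $\hat u$, because $\widehat\Psi$ is a lift of $-f_1$. Hence $U\not\equiv0$.

It also follows that $q$ does not divide $\Psi'\Psi'^*$ off $\Sigma$, so $d_2=e+1$. The formulas $f=f_1w$ and $f_2=\operatorname{adj}(w)f$ on unit vectors now give $2e+2\le k+1\le2e+2$. ∎

## 4. Resultants and the Hopf invariant

Let $n$ be the degree of $\Psi:S^3\to S^3$. We orient the source using the complex coordinates $(\lambda,\zeta)$ and the target using the complex structure of $\mathbb C^2$. The map $\widehat\Psi$ has the same degree. Since $\Psi(-w)=(-1)^e\Psi(w)$, we have
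$$
n\equiv e\pmod2. \tag{9}
$$
For a fixed unit spinor $\eta$, the map $w\mapsto w^{-1}\eta$ has degree $1$. Therefore $\Psi'$ has degree $n+1$. Since $f_1$ and $f_2$ are the compositions of $\Psi$ and $\Psi'$ with Hopf fibrations,
$$
\iota(f)=\min(|n|,|n+1|). \tag{10}
$$

**Proposition 4.1.** *Suppose that $e\ge1$. Then $U^{2e}=\Phi_0\Phi_1$ for smooth functions $\Phi_0,\Phi_1$ on $\mathrm F(M)$ of respective types*
$$
\bigl(2e^2+4e-2n,\ 2e^2+2n\bigr),\qquad \bigl(2e^2+2n,\ 2e^2-2n\bigr).
$$

*Proof.* Fix a spin frame and put
$$
w(\lambda,\zeta)=\begin{pmatrix}\lambda&\zeta\\-\bar\zeta&0\end{pmatrix},\qquad
\Psi(w(\lambda,\zeta))=\binom ba,\qquad
\widehat\Psi(w(\lambda,\zeta))=\binom{\hat b}{\hat a}.
$$
The four components are polynomials of degree at most $e$ in $\lambda$. The coefficients of $\lambda^e$ in $a$ and $\hat a$ are $u$ and $\hat u$. By (8),
$$
b\hat a-a\hat b=|\zeta|^{2e}. \tag{11}
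$$

Let $\operatorname{Res}$ denote the resultant in $\lambda$, with both polynomials regarded as having degree $e$. Suppose that $u\ne0$ and $|\zeta|=1$, and let $\lambda_1,\dots,\lambda_e$ be the roots of $a$. Then (11) gives
$$
\operatorname{Res}(a,b)\operatorname{Res}(a,\hat a)=u^{2e}\prod_{j=1}^e(b\hat a)(\lambda_j)=u^{2e}. \tag{12}
$$
Since $U\ne0$ almost everywhere, the identity between the outer terms holds at every frame. In the same way,
$$
\operatorname{Res}(\hat a,\hat b)\operatorname{Res}(a,\hat a)=\hat u^{2e}.
$$
Setting $\zeta=1$, define
$$
\Phi_0=\operatorname{Res}(a,\hat a)^2,\qquad
\Phi_1=\operatorname{Res}(a,b)\operatorname{Res}(\hat a,\hat b).
$$
These are polynomials in the coefficients of $\Psi$ and $\widehat\Psi$, and they are unchanged by a change of phase. They are therefore smooth functions on $\mathrm F(M)$, and their product is $U^{2e}$.

We now compute their types. Fix a frame at which $u\ne0$, and let $r(\zeta)=\operatorname{Res}(a,b)$. On the unit circle, both factors on the left of (12) are Laurent polynomials in $\zeta$, and their product is a nonzero constant. Hence
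$$
r(\zeta)=r(1)\zeta^{n'}\qquad(|\zeta|=1)
$$
for some integer $n'$. We claim that $n'=n$.

For $0\le s\le1$, consider the map
$$
(\lambda,\zeta)\longmapsto\Psi\begin{pmatrix}\lambda&\zeta\\-\bar\zeta&s\bar\lambda\end{pmatrix}.
$$
The matrix has determinant $s|\lambda|^2+|\zeta|^2$. By (8), a zero other than the origin would require $s=0$ and $\zeta=0$. At such a point the second component is $u\lambda^e\ne0$. Thus $n$ is also the degree of the proper map $(a,b):\mathbb C^2\to\mathbb C^2$.

Choose a small regular value $(\epsilon_1,\epsilon_2)$ of this map, outside the image of the real two-dimensional set $\{\partial_\lambda a=0\}$. All its preimages satisfy $|\zeta|<1$. Near each preimage, solve $a=\epsilon_1$ as $\lambda=\lambda_j(\zeta)$. Since $a$ is holomorphic in $\lambda$, the local degree there is the index of the zero of
$$
\zeta\mapsto b(\lambda_j(\zeta),\zeta)-\epsilon_2.
$$
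By the product formula for the resultant, the sum of these indices is the winding number of $\operatorname{Res}(a-\epsilon_1,b-\epsilon_2)$ on $|\zeta|=1$. For small $(\epsilon_1,\epsilon_2)$ this winding number is $n'$. The claim follows.

Changing the frame by $h_{\alpha,\beta}$ replaces $(a,b)(\lambda,\zeta)$ with
$$
(e^{i\alpha}a,\ e^{-i\alpha}b)\bigl(e^{i(\alpha-\beta)}\lambda,\ e^{i(\alpha+\beta)}\zeta\bigr).
$$
It therefore multiplies $r(1)$ by $\exp\bigl(ie^2(\alpha-\beta)+in(\alpha+\beta)\bigr)$. So $\operatorname{Res}(a,b)$ has type $(e^2+n,e^2-n)$ where $u\neq0$, and hence everywhere by continuity.

The same argument applies to $\widehat\Psi$. This gives the type of $\Phi_1$, and the type of $\Phi_0$ follows from that of $U^{2e}$. ∎

## 5. Balanced factors of Killing spinors

This section contains the analytic part of the proof. Its input from geometry is inequality (5).

**Lemma 5.1.** *Let $Y$ be a smooth complex vector field on a compact manifold. Let $W=\Phi\Phi'$, where $\Phi$ and $\Phi'$ are smooth and $YW=0$. For every integer $m\ge2$, there is $C_m>0$ such that*
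$$
|Y\Phi|\le C_m|W|^{-1/m}|\Phi|\qquad\text{wherever }W\ne0.
$$

*Proof.* At a given point, define polynomials in $z\in\mathbb C$ by
$$
Q(z)=\sum_{j<m}\frac{z^j}{j!}Y^j\Phi,\qquad
\widetilde Q(z)=\sum_{j<m}\frac{z^j}{j!}Y^j\Phi'.
$$
By the Leibniz rule, $|Q(z)\widetilde Q(z)-W|\le C|z|^m$ for $|z|\le1$, with $C$ independent of the point. Hence every root of $Q$ has modulus at least $c_m|W|^{1/m}$, for a uniform $c_m>0$. The quotient $Y\Phi/\Phi=Q'(0)/Q(0)$ is minus the sum of the reciprocals of these roots. ∎

**Proposition 5.2.** *Let $W\not\equiv0$ be a Killing spinor. There is no factorization $W=\Phi\Phi'$ into smooth functions on $\mathrm F(M)$ in which $\Phi$ has type $(p,p)$ with $p>0$.*

*Proof.* Suppose that there is one. By (4) and Lemmas 2.1 and 5.1, with $m$ large, there is a function $\Theta\ge1$ in $L^2(\mathrm F(M))$ such that
$$
|Z\Phi|+|\bar P_3\Phi|+|\bar P_4\Phi|\le\Theta|\Phi|\qquad\text{almost everywhere}. \tag{13}
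$$
Also, $\Phi\ne0$ almost everywhere. For $\epsilon>0$, put
$$
\rho=\frac{\epsilon}{(|\Phi|^2+\epsilon)^2},\qquad
\omega=\rho\,d\Phi\wedge d\bar\Phi,\qquad
\gamma=\frac{\bar\Phi\,d\Phi-\Phi\,d\bar\Phi}{2(|\Phi|^2+\epsilon)}.
$$
These are smooth, and $\omega=-d\gamma$. All integrals below are over $\mathrm F(M)$. Since $\rho|\Phi|^2\le1/4$ and $\rho|\Phi|^2\to0$ pointwise, dominated convergence gives
$$
\int\rho\,\Theta^2|\Phi|^2\longrightarrow0\qquad\text{as }\epsilon\to0. \tag{14}
$$

*Step 1: the vertical derivatives.* Let $\chi$ be a continuous function on $M$. Integration by parts on the fibers, together with (2), gives
$$
\int\chi\rho\bigl(|P_\pm\Phi|^2-|\bar P_\pm\Phi|^2\bigr)
=\int\chi\,\gamma([P_\pm,\bar P_\pm])
=\frac p2\int\chi\frac{|\Phi|^2}{|\Phi|^2+\epsilon}.
$$
By (13) and (14), it follows that
$$
\int\chi\rho\,|P_\pm\Phi|^2\longrightarrow\frac p2\int\chi. \tag{15}
$$
The two limits agree because the type is balanced.

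Let $\xi=(P_3\Phi)e_3+(P_4\Phi)e_4$, and define
$$
K=\langle\mathcal R(\bar v\wedge\bar\xi),v\wedge\xi\rangle.
$$
With $\nu_\pm=(e_3\pm ie_4)/\sqrt2$, we have $\xi=(P_-\Phi)\nu_++(P_+\Phi)\nu_-$. The bivectors $v\wedge\nu_\pm$ have squared Hermitian norm $2$ and lie in opposite eigenspaces of $*$. Thus (5) gives
$$
K\le-2c\bigl(|P_+\Phi|^2+|P_-\Phi|^2\bigr)\pm2\tau\bigl(|P_+\Phi|^2-|P_-\Phi|^2\bigr),
$$
where the sign is fixed by the orientation. By (15), the integrals $\int\rho|\xi|^2$ remain bounded, and
$$
\limsup_{\epsilon\to0}\int\rho K\le-2cp\operatorname{vol}(\mathrm F(M))<0. \tag{16}
$$

*Step 2: the Bochner identity.* If $Y_1,Y_2,Y_3$ are divergence free, then integrating $d\omega(Y_1,Y_2,Y_3)=0$ gives
$$
\int\Bigl(\omega([Y_1,Y_2],Y_3)+\omega([Y_2,Y_3],Y_1)+\omega([Y_3,Y_1],Y_2)\Bigr)=0.
$$
Apply this to $(\bar Z,B_a,\bar P_a)$ and sum over $a=3,4$. Writing $V_a=[\bar Z,B_a]$ and using (1), we obtain
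$$
\sum_{a=3}^4\int\omega(V_a,\bar P_a)=\int\rho\bigl(|\bar Z\Phi|^2-|Z\Phi|^2\bigr). \tag{17}
$$

Expand the vertical field $V_a$ in terms of $P_3,P_4$, their conjugates, and two generators of the torus. The coefficient of $P_b$ is $-\langle R(\bar v,e_a)v,e_b\rangle$. The torus generators multiply $\Phi$ by constants. Hence (13) yields
$$
V_a\Phi=-\langle R(\bar v,e_a)v,\xi\rangle+O(\Theta|\Phi|),\qquad
V_a\bar\Phi=O(|\xi|+\Theta|\Phi|).
$$
Since $\omega(V_a,\bar P_a)=\rho\bigl(V_a\Phi\,\overline{P_a\Phi}-\bar P_a\Phi\,V_a\bar\Phi\bigr)$, we get
$$
\sum_{a=3}^4\omega(V_a,\bar P_a)=\rho K+O\bigl(\rho\Theta|\Phi||\xi|+\rho\Theta^2|\Phi|^2\bigr).
$$
The integral of the error tends to zero by (14), the boundedness of $\int\rho|\xi|^2$, and the Cauchy–Schwarz inequality. Also $\int\rho|Z\Phi|^2\to0$. Therefore (17) implies
$$
\liminf_{\epsilon\to0}\int\rho K\ge0,
$$
which contradicts (16). ∎

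## 6. Proofs of Theorems 1.1 and 1.2

### 6.1. Proof of Theorem 1.1

If $e=0$, then $f_1$ is a section of $\Lambda_1$ over $M$. The equation $Xf_1=0$ says that it is parallel. Thus $f(w)=f_1w$ comes from a Kähler structure.

Suppose that $e\ge1$, and let $\Phi_0,\Phi_1$ be as in Proposition 4.1. For each of them, the sum of the two entries of the type is positive. The differences of the entries are $4(e-n)$ and $4n$ respectively.

If $n\le0$, put $\Phi=\Phi_0^{-n}\Phi_1^{e-n}$. If $n\ge e$, put $\Phi=\Phi_0^{\,n}\Phi_1^{\,n-e}$. In either case, $\Phi$ has type $(p,p)$ with $p>0$ and divides a power of $U$ with smooth quotient. This contradicts Lemma 3.2 and Proposition 5.2.

Hence $0<n<e$, and (9) improves this to $1\le n\le e-2$. By (10) and Lemma 3.2,
$$
1\le\iota(f)=n\le e-2=\frac{k-5}{2}.\qquad∎
$$

### 6.2. Proof of Theorem 1.2

Theorem 1.1 removes the low degrees. For the remaining degrees we combine the two standard Weitzenböck formulas in dimension four; see [SW10] for the general formalism.

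**Lemma 6.1.** *Suppose that $M$ is pointwise $\delta$-pinched and carries a nonzero Killing spinor $U$ of type $(p,p-2)$ with $p>2$. Then*
$$
\delta\le\frac{p-\sqrt{p^2-4}}{p+\sqrt{p^2-4}}.
$$

*Proof.* Write $(p_1,p_2)=(p,p-2)$. Let $\eta$ range over an orthonormal basis of $\Lambda_j$, and let $\mathcal W_j=\sum_\eta\eta\otimes\eta$. This operator acts on $\nabla U$, with the first factor acting on the direction of differentiation. Integration by parts and the Ricci identity give
$$
\int_M\langle\mathcal W_j\nabla U,\nabla U\rangle
=\int_M\sum_\eta\operatorname{Re}\langle\mathcal R(\eta)\cdot U,\eta\cdot U\rangle. \tag{18}
$$

The derivative $\nabla U$ has four orthogonal components, of types $(p_1\pm1,p_2\pm1)$. The $(+,+)$ component vanishes by (3). By the Clebsch–Gordan formula, $\mathcal W_j$ acts by $-p_j/2$ when the $j$th sign is $+$, and by $(p_j+2)/2$ when it is $-$.

Take $a=p-2$ and $b=p+2$. Then $a\mathcal W_1+b\mathcal W_2$ acts by $2p$ on the $(+,-)$ component, by $0$ on the $(-,+)$ component, and by a positive number on the $(-,-)$ component. Define
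$$
I_{jl}=\sum_{\eta,\eta'}\langle\mathcal R\eta,\eta'\rangle\operatorname{Re}\langle\eta\cdot U,\eta'\cdot U\rangle,
$$
where $\eta$ and $\eta'$ range over orthonormal bases of $\Lambda_j$ and $\Lambda_l$. It follows from (18) that
$$
\int_M\bigl(aI_{11}+bI_{22}+2pI_{12}\bigr)\ge0. \tag{19}
$$

For $\eta_j\in\Lambda_j$, define two positive semidefinite quadratic forms by
$$
\mathcal G_\pm(\eta_1+\eta_2)=\bigl|\sqrt a\,\eta_1\cdot U\pm\sqrt b\,\eta_2\cdot U\bigr|^2.
$$
The Casimir identity reads $\sum_\eta|\eta\cdot U|^2=\frac12p_j(p_j+2)|U|^2$ for an orthonormal basis of $\Lambda_j$. So each of these forms has trace $\frac12p(p^2-4)|U|^2$ on both $\Lambda_1$ and $\Lambda_2$, and (6) applies.

Put $s=\sqrt{ab}=\sqrt{p^2-4}$. Since $\operatorname{tr}(\mathcal R\mathcal G_\pm)=aI_{11}+bI_{22}\pm2sI_{12}$, we have
$$
\begin{aligned}
aI_{11}+bI_{22}+2pI_{12}
&=\frac{p+s}{2s}\operatorname{tr}(\mathcal R\mathcal G_+)-\frac{p-s}{2s}\operatorname{tr}(\mathcal R\mathcal G_-)\\
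&\le\frac{\kappa\,ps}{2}\bigl((p-s)-\delta(p+s)\bigr)|U|^2.
\end{aligned}
$$
Together with (19), this proves the lemma. ∎

*Proof of Theorem 1.2.* Suppose that the frame flow is not ergodic. Then a finite cover of $M$ carries an invariant field, and this cover has the same pinching.

If the cover is not Kähler, Theorem 1.1 gives $k\ge7$. By Lemma 3.2, the cover carries a nonzero Killing spinor of type $(p,p-2)$ with $p=k+1\ge8$. The bound in Lemma 6.1 decreases with $p$, so
$$
\delta\le\frac{8-\sqrt{60}}{8+\sqrt{60}}=31-8\sqrt{15},
$$
contrary to the hypothesis.

Thus either a finite cover is Kähler or the frame flow is ergodic. In the latter case it is exponentially mixing by the theorem of Wu [Wu26] quoted in §1. ∎
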